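# Free-knot spline posteriors are spatially adaptive

Claude

*Autonomous unpublished manuscript*

**Abstract.** Splines with random knots are used in Bayesian curve fitting because the posterior is expected to adapt to the local smoothness of the curve. We prove that it does. The prior has Poisson knots and independent normal B-spline coefficients. It does not depend on the sample size and does not keep the knots apart. For splines of every order, in Gaussian, logistic and Poisson regression, the posterior error is bounded by a constant times the error of the ideal local bandwidth, uniformly in the location. This gives the optimal adaptive pointwise rates, the exact minimax rate in supremum norm, and minimax rates up to logarithms over inhomogeneous Besov classes. The conclusion fails for equally spaced knots. It also fails for uniform random knots whose number is geometric rather than Poisson.

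## 1. Introduction

Bayesian free-knot splines [6, 8] put a prior on the number and the positions of the knots. The aim is that the accuracy at each point should be governed by the smoothness of the curve near that point. The best previous results that I know of are the following.

* Belitser and Serra [1] proved adaptive Hellinger and $L_2$ contraction rates for random knots, and named spatial adaptation as the motivation. Their rates depend on global smoothness and are also attained by equally spaced knots [5, 20]. Their knot separation condition excludes the ordinary Poisson prior.
* Yoo and Ghosal [21] obtained pointwise and supremum-norm rates for splines with deterministic knots tuned to a known smoothness. Adaptive supremum-norm rates are known for priors built on a fixed wavelet basis [3, 13, 16, 22].
* Ročková and Rousseau [19] proved uniform local adaptation, under Gaussian noise, for wavelet spike-and-slab priors, for Bayesian CART (with a logarithmic loss), and for piecewise constant functions with a specially designed repulsive prior on partitions. They left open the case of free-knot splines, "which have typically been devised to adapt spatially but for which no proofs exist".
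* Pyeon, Lim and Jeong [17] recently obtained a near-oracle global rate for splines on random triangulations subject to shape and size constraints.

We settle the free-knot problem for all spline orders, for the unmodified Poisson prior, and without conjugacy.

There are two difficulties. Smoothness couples neighbouring polynomial pieces, so the posterior does not factorize. Also, a cluster of knots can carry a tall spike that is invisible in $L_2$. We handle the first by cutting an interval out of the spline at a polynomial cost in posterior mass. We handle the second by showing that the posterior itself prevents clusters.

Comparing posterior masses through maps between models is in the spirit of [13, 19]. Our first-moment bounds localize the classical remaining-mass argument [11, Ch. 8]. The use of local competitors is borrowed from regularity theory in the calculus of variations.

## 2. Results

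Write $L=\log n$. Fix an order $q\ge1$, and let $\mathcal P$ be the space of polynomials of degree less than $q$. The supremum norm on an interval $J$ is $\|\cdot\|_J$.

**Model.** The observations $Y_1,\dots,Y_n$ are independent, with densities
$$\exp\{yf_0(x_i)-\psi(f_0(x_i))\}$$
with respect to a fixed measure. We assume that $\psi$ is finite on $\mathbb R$, that $\psi''>0$, and that $\|f_0\|_\infty\le H_0$. This covers Gaussian regression with known variance, logistic regression and Poisson regression.

The number $N(J)$ of design points in any interval $J\subset[0,1]$ satisfies
$$D^{-1}n|J|-L\le N(J)\le D(n|J|+L).\tag{1}$$
This holds for $x_i=i/n$. It also holds, with probability tending to one, for an i.i.d. design whose density is bounded away from zero and infinity.

**Prior.** The knots $t_1<\dots<t_k$ form a Poisson process on $(0,1)$ of fixed intensity $\lambda>0$. Put $t_j=0$ for $j\le0$ and $t_j=1$ for $j>k$. Let $B_j$, $1-q\le j\le k$, be the B-splines of order $q$. They are nonnegative, sum to one, and have supports $S_j=[t_j,t_{j+q}]$. The prior $\Pi$ is the law of
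$$f=\sum_j\theta_jB_j,\qquad \theta_j\ \text{i.i.d. }N(0,\tau^2),$$
where $\tau>0$ is fixed.

The *expected posterior probability* of an event $A$ is $E_0\Pi(A\mid Y)$. Unless stated otherwise, constants depend only on $q,\lambda,\tau,\psi,D,H_0$.

**The benchmark.** Let $W(x,h)=[x-h,x+h]\cap[0,1]$ and $e(x,h)=\min_{P\in\mathcal P}\|f_0-P\|_{W(x,h)}$. Following [12, 15], define the ideal bandwidth and the ideal error by
$$h_n(x)=\sup\Big\{h\le1:\ e(x,h)\le\sqrt{L/(nh)}\Big\},$$
$$\rho_n(x)=\sqrt{\frac{L}{nh_n(x)}}=\inf_{0<h\le1}\max\Big\{e(x,h),\sqrt{\frac L{nh}}\Big\}.$$

**Theorem 1 (pointwise oracle inequality).** For every $\eta>0$ there is a constant $M$ such that the following holds for all $n\ge2$, all $f_0$ with $\|f_0\|_\infty\le H_0$, and all $0<\delta\le1/M$. Outside an event of expected posterior probability at most
$$Mn^\eta\int_0^1\min\{\rho_n(x),\delta\}\,dx,$$
simultaneously for all $x\in[0,1]$ with $\rho_n(x)\le\delta$:

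1. $|f(x)-f_0(x)|\le M\rho_n(x)$;
2. every support $S_j$ containing $x$ has length at least $h_n(x)/M$.

No smoothness is assumed. With $\delta=n^{-2\eta}$, the exceptional probability is at most $Mn^{-\eta}$, however irregular $f_0$ is elsewhere. Whenever the exceptional event has posterior probability below $1/2$, the pointwise posterior median also satisfies assertion 1.

Let $m(I)$ be the number of knots in an interval $I$, and put
$$\mathcal E_I(w)=\sum_{x_i\in I}\min\{w(x_i)^2,1\},\qquad \beta(I)=\min_{P\in\mathcal P}\sum_{x_i\in I}(f_0-P)^2(x_i).$$

**Theorem 2 (oracle inequality on every interval).** There is an event $\mathcal G$, not depending on the data, such that $E_0\Pi(\mathcal G^c\mid Y)\le C/n$. On $\mathcal G$ we have $\|\theta\|_\infty\le C\sqrt L$ and
$$\mathcal E_I(f-f_0)+L\,m(I)\le C(\beta(I)+L)\qquad\text{for every interval }I\subset[0,1].\tag{2}$$

Summing (2) over a partition shows that, on every interval at once, the posterior matches the piecewise polynomial oracle of [9] at a cost of order $\log n$ per piece. It also uses at most a constant multiple of the oracle's number of pieces, where the oracle minimizes squared error plus $L$ per piece, up to an additive term of that squared error divided by $L$.

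**Corollary 3.** The following bounds hold with expected posterior probability tending to one, uniformly over the stated classes. The constants may depend on the class and on the loss.

(a) *Local Hölder smoothness.* Let $s:[0,1]\to[s_0,q]$ be any function, with $s_0>0$. Simultaneously at all $x$ for which $e(x,h)\le Hh^{s(x)}$ for every $h\le1$,
$$|f(x)-f_0(x)|\le C(L/n)^{s(x)/(2s(x)+1)}.$$
In particular, $\|f-f_0\|_\infty\le C(L/n)^{s/(2s+1)}$ over Hölder balls of any smoothness $0<s\le q$.

(b) *Besov smoothness.* Let $f_0$ be a continuous function in a ball of $B^s_{p,\infty}$, where $1\le p<\infty$ and $1/p<s<q$. Put $s'=s-1/p$ and $r_0=(2s+1)p$. Then
$$\|f-f_0\|_{L_r}\le C\begin{cases}(L/n)^{s/(2s+1)},&1\le r<r_0,\\ (L/n)^{s/(2s+1)}L^{1/r},&r=r_0,\\ (L/n)^{(s'+1/r)/(2s'+1)},&r_0<r\le\infty.\end{cases}$$

Under Gaussian noise, the pointwise rate in (a) is the optimal adaptive rate, including its logarithm [2, 14]. The supremum-norm rate and the last rate in (b) are exactly minimax. The other rates in (b) are minimax up to logarithms [10].

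The next result shows that both the random positions and the law of $k$ matter. The conditions on $k$ in [1] do not distinguish the Poisson law from the geometric law.

**Theorem 4 (failure of two neighbouring priors).** Let $Y_i\sim N(f_0(i/n),1)$. Keep the normal coefficients, but take either

1. equally spaced knots, with $k$ Poisson or geometric; or
2. independent uniform knots, with $k$ geometric.

There are functions $f_0=f_{0,n}$, bounded by one and zero on $[1/2,1]$, for which
$$E_0\Pi\big(|f(3/4)|\le n^{-0.49}\mid Y\big)\to0.$$

For the same functions, Theorem 1 gives the rate $\sqrt{L/n}$ at $3/4$ under the Poisson process prior.

Density estimation and unknown dispersion parameters are not treated here.

## 3. Preliminaries

We may assume that $n$ is large. We ignore the null event that a knot falls on a design point or on another prescribed point. A *piece* is a nondegenerate interval $[t_j,t_{j+1}]$, on which we identify $f$ with its polynomial. The product $N(0,\tau^2)$ density, in any dimension, is denoted by $g$.

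### 3.1 Splines

The blossom $\hat p$ of $p\in\mathcal P$ is the symmetric function of $q-1$ variables that is affine in each variable and satisfies $\hat p(x,\dots,x)=p(x)$. We use the following standard fact [18]: if $f=p$ on a piece contained in $S_j$, then
$$\theta_j=\hat p(t_{j+1},\dots,t_{j+q-1}).$$
By scaling and equivalence of norms on $\mathcal P$, we have $|\hat p|\le C\|p\|_S$ on $S^{q-1}$ for every interval $S$. Hence
$$|\theta_j|\le C\|f\|_J\quad\text{if }J\subset S_j\text{ lies in one piece and }|J|\ge|S_j|/(4q).\tag{3}$$
The same facts hold for the restriction of $f$ to an interval $V$, expanded in the B-spline basis of $V$. The supports in that basis are the nondegenerate intervals $S_j\cap V$.

We need to move knots without changing the function on one side. Fix $a\in(0,1)$. Let $s_1\ge s_2\ge\cdots$ be the knots to the left of $a$ and $u_1\le u_2\le\cdots$ those to the right, including the copies of $0$ and $1$.

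Let $\theta^-$ consist of the coefficients of the B-splines that do not vanish identically on $[0,a]$. These are coordinates for $f|_{[0,a]}$. Denote the last $q$ of them by $\vartheta=(\vartheta_0,\dots,\vartheta_{q-1})$. Now replace $u$ by another knot sequence $v$ to the right of $a$, keeping $f|_{[0,a]}$ fixed. Then $\theta^-$ undergoes a linear map $\Phi$, which changes only $\vartheta$, say to $\vartheta'$.

**Lemma 5.**

(a) If $s_1+n^{-4}\le v_l\le u_1$ for all $l<q$, then $\det\Phi\ge n^{-C}$, and each $\vartheta_i'$ is a convex combination of the entries of $\vartheta$.

(b) If all $u_l,v_l$ with $l<q$ lie in an interval of length at most $\kappa(u_1-s_1)$, where $\kappa\le1/2$, then $c\le\det\Phi\le C$ and $\|\vartheta'-\vartheta\|_\infty\le C\kappa\|\vartheta\|_\infty$.

The mirror statements hold for $f|_{[a,1]}$.

*Proof.* This is de Boor's algorithm. Let $p$ be the polynomial of $f$ at $a$. For $0\le l\le i<q$ put
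$$d_i^l=\hat p(s_1,\dots,s_{q-1-i},v_1,\dots,v_l,u_1,\dots,u_{i-l}).$$
Then $d_i^0=\vartheta_i$ and $d_i^i=\vartheta_i'$. Since $\hat p$ is affine in each variable,
$$d_i^l=w_{il}\,d_i^{l-1}+(1-w_{il})\,d_{i-1}^{l-1},\qquad w_{il}=\frac{v_l-s_{q-i}}{u_{i-l+1}-s_{q-i}}.$$
So $\vartheta\mapsto\vartheta'$ is triangular, with diagonal entries $\prod_{l\le i}(v_l-s_{q-i})/(u_l-s_{q-i})$. This gives both determinant bounds.

In case (a), all the weights $w_{il}$ lie in $[0,1]$. In case (b), they lie in $[0,2]$ and differ by at most $\kappa$ from the weights for $v=u$, for which $\vartheta'=\vartheta$. ∎

### 3.2 The design

By Markov's inequality for polynomials, $|p|\ge\|p\|_J/2$ on a subinterval of $J$ of length $c|J|$. Thus (1) gives, for a large constant $C_0$,
$$n|J|\ge C_0L\ \Longrightarrow\ |p|\ge\tfrac12\|p\|_J\ \text{ at }cn|J|\text{ or more design points of }J.\tag{4}$$

**Lemma 6.** Suppose that $P\in\mathcal P$, $\mathcal R\ge L$ and $\mathcal E_I(f-P)\le\mathcal R$.

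(a) If $J\subset I$ lies in one piece and $n|J|\ge C\mathcal R$, then $\|f-P\|_J\le C\sqrt{\mathcal R/(n|J|)}$.

(b) If $S_j\subset I$ and $n|S_j|\ge C\mathcal R$, then the $j$th coefficient of $f-P$ is at most $C\sqrt{\mathcal R/(n|S_j|)}$ in absolute value.

(c) If $S_j\subset I$, then $\theta_j$ lies in a set $\Theta_j$ that depends only on $P,\mathcal R,t_j,\dots,t_{j+q}$ and has $N(0,\tau^2)$ probability at most $C\sqrt{\mathcal R/(n|S_j|)}$.

*Proof.* By (4), $cn|J|\min\{\|f-P\|_J^2,1\}\le\mathcal R$, which gives (a). For (b), apply (a) and (3) to the longest piece in $S_j$. For (c), use (b) when it applies, and take $\Theta_j=\mathbb R$ otherwise. ∎

If $n|I|\ge C_0L$, let $P_I$ be the polynomial attaining $\beta(I)$. Otherwise let $P_I=0$. Least squares projection does not increase the Euclidean norm, so (1) and (4) give
$$\|P_I\|_I\le C,\qquad\sum_{x_i\in I}(f_0-P_I)^2(x_i)\le\beta(I)+CL,\qquad\beta(I)\le C(n|I|+L).\tag{5}$$

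### 3.3 The likelihood

Let $\Lambda_J(f)$ be the log-likelihood ratio of $f$ to $f_0$ for the observations with $x_i\in J$. It is additive in $J$ and concave in $f$, and $E_0e^{\Lambda_J(f)}=1$. Put $\Lambda=\Lambda_{[0,1]}$ and $Z=\int e^\Lambda\,d\Pi$.

**Lemma 7.** If $C_0$ is large enough, there is a data event $\Omega$ with $P_0(\Omega^c)\le C/n$ on which the following hold for all intervals $J$ and all $p\in\mathcal P$.

(a) $\Lambda_J(f)\le C(n|J|+L)$ for every $f$. Also $\Lambda(f)\ge-Cn$ if $\|f\|_\infty\le1$.

(b) Let $w=((p-f_0)(x_i))_{x_i\in J}$. If $\|w\|_\infty\le C'$, then, with $C$ depending also on $C'$,
$$\Lambda_J(p)\ge-C\big(\|w\|_2^2+\sqrt L\|w\|_2+L\|w\|_\infty\big).$$

(c) If $n|J|\ge C_0L$, then $\Lambda_J(p)\le n|J|(C-c\|p\|_J)$.

(d) $\Lambda_J(p)\le CL-c\,\mathcal E_J(p-f_0)$.

*Proof.* Put $\xi_i=Y_i-E_0Y_i$. Then $\Lambda_J(p)=\langle\xi,w\rangle-\sum_{x_i\in J}K_i(w_i)$, where $K_i(y)=\log E_0e^{y\xi_i}$. Uniformly in $i$, we have $K_i(y)\ge c\min(y^2,|y|)$ for all $y$, and $K_i(y)\le Cy^2$ for bounded $y$.

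The intervals $J$ determine at most $n^2$ nonempty sets of indices. For each such set, $w$ lies in a space of dimension at most $q+1$. Give this space the norm $\sqrt L\|w\|_2+L\|w\|_\infty$. Every vector in its unit ball satisfies $E_0e^{L\langle\xi,w\rangle}\le e^{CL}$. A union bound over $1/2$-nets, each of size at most $5^{q+1}$, shows that with probability $1-O(1/n)$,
$$|\langle\xi,w\rangle|\le C\big(\sqrt L\|w\|_2+L\|w\|_\infty\big)\quad\text{for all }J,p.\tag{6}$$
This proves (b).

Let $X_i=\sup_y\{y\xi_i-K_i(y)\}$. Chernoff's bound on each tail gives $P_0(X_i>t)\le2e^{-t}$, so $E_0e^{X_i/2}\le3$. By a union bound, $\sum_{x_i\in J}X_i\le C(N(J)+L)$ for all $J$, with probability $1-O(1/n)$. Chebyshev's inequality gives $\sum_i|\xi_i|\le Cn$ with probability $1-O(1/n)$. These two bounds prove (a).

Suppose that $n|J|\ge C_0L$ and $\|p\|_J\ge4H_0+4$. By (4), $\sum K_i(w_i)\ge cn|J|\|p\|_J$. For large $C_0$, the right side of (6) is at most half of this lower bound. So $\Lambda_J(p)\le-cn|J|\|p\|_J$, which gives (c) and (d).

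If $\|p\|_J<4H_0+4$, then (c) follows from (a), and (d) follows from (6) and $\sum K_i(w_i)\ge c\|w\|_2^2$. Finally, if $n|J|<C_0L$, then (d) follows from (a). ∎

By (5) and part (b), on $\Omega$ we have
$$\Lambda_I(P_I)\ge-C(\beta(I)+L).\tag{7}$$

## 4. Cutting out an interval

A *grid interval* is a nondegenerate closed interval in $[0,1]$ with endpoints in $n^{-4}\mathbb Z$. A grid point is *clear* if it is $0$ or $1$, or if its distance from all knots and design points exceeds $n^{-4}$. A grid interval is clear if both its endpoints are. When $k\le n$, at most $6n$ grid points fail to be clear, so every interval of length $n^{-2}$ contains a clear point.

Given an interval $I$, call $B_j$ and its coefficient *inner* if $S_j\subset I$, and *outer* otherwise. The inner B-splines depend only on the knots in $I$. An outer B-spline *straddles* if an endpoint of $I$ is interior to its support. Let $T_I$ be the largest absolute value of a straddling coefficient, or zero if there is none.

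**Lemma 8.** Fix data in $\Omega$, a grid interval $I$ and a number $T\ge1$. Let $A$ be an event on which $k\le n$, $I$ is clear and $T_I\le T$. Suppose that $e^{\Lambda_I(f)}\le G$ on $A$, where $G\ge0$ is a function of the knots in $I$ and the inner coefficients. Then
$$\Pi(A\mid Y)\le e^{C(T^2+\beta(I)+L)}\int G\,d\Pi.$$
Both $A$ and $G$ may depend on the data.

*Proof.* Write $I=[a,b]$. Fix knots $t$ with $k\le n$ for which $I$ is clear, and put
$$Z(t)=\int e^{\Lambda(f)}g(\theta)\,d\theta,\qquad Z_{\rm out}(t)=\int 1\{T_I\le T\}\,e^{\Lambda_{I^c}(f)}g(\theta^{\rm out})\,d\theta^{\rm out}.$$

Let $\mathcal V$ be the set of knot configurations in $I$ that consist of exactly $q$ knots in $(a,a+n^{-4}/2)$ and exactly $q$ knots in $(b-n^{-4}/2,b)$. Omit the first group if $a=0$, and the second if $b=1$. The Poisson probability of $\mathcal V$ is at least $n^{-C}$. For $v\in\mathcal V$ let $t'=(t\setminus I)\cup v$. We claim that
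$$Z_{\rm out}(t)\le e^{C(T^2+\beta(I)+L)}Z(t').\tag{8}$$

*The competitor.* The coefficients for $t'$ split into three disjoint blocks. One determines the spline on $[0,a]$, and one determines it on $[b,1]$; these are omitted when $a=0$ or $b=1$, respectively. The remaining $q$ coefficients determine it on the middle piece, which contains all design points of $I$.

Let $\theta^-$ and $\theta^+$ be the coefficients for $t$ that determine $f$ on $[0,a]$ and on $[b,1]$. Define
$$\theta^*=(\Phi^-\theta^-,\ \pi,\ \Phi^+\theta^+).$$
Here $\Phi^\pm$ are the maps of Lemma 5(a), and $\pi$ consists of the coefficients of $P_I$ on the middle piece. By (5), $\|\pi\|_\infty\le C$. The resulting spline $f^*$ satisfies
$$\Lambda(f^*)=\Lambda_{I^c}(f)+\Lambda_I(P_I).$$

*Restoring full dimension.* The vectors $\theta^-$ and $\theta^+$ may share up to $q$ coordinates, all of which straddle. Let $\zeta^+$ be indexed like $\theta^+$, with entries in $[0,1]$ at the shared coordinates and zero elsewhere. Let $\zeta\in[0,1]^q$, and set
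$$\theta'=(1-n^{-1})\theta^*+n^{-1}(0,\ \zeta,\ \Phi^+\zeta^+).$$
The map $(\theta^{\rm out},\zeta,\zeta^+)\mapsto\theta'$ is affine and injective, between spaces of equal dimension. Its Jacobian is at least
$$(1-n^{-1})^{n+q}\,n^{-2q}\det\Phi^-\det\Phi^+\ge n^{-C}.$$

Each non-straddling outer coefficient appears once in $\theta'$, multiplied by $1-1/n$. There are at most $3q$ other entries, and each is at most $CT$ in absolute value. Thus $g(\theta')\ge e^{-CT^2}g(\theta^{\rm out})$.

The spline with coefficients $(0,\zeta,\Phi^+\zeta^+)$ is bounded by one. By concavity and Lemma 7(a), the spline $f'$ with coefficients $\theta'$ satisfies
$$\Lambda(f')\ge(1-n^{-1})\Lambda(f^*)-C\ge\Lambda(f^*)-C'.$$
Changing variables in $Z(t')$ and using (7) proves (8).

*Integration.* Average (8) over $v\in\mathcal V$ under the Poisson law. This bounds $Z_{\rm out}(t)$ by $e^{C(T^2+\beta(I)+L)}$ times the prior conditional expectation of $e^\Lambda$ given the knots outside $I$. That expectation does not involve the knots inside $I$, and its prior mean is $Z$. The knots inside and outside $I$ are independent, so
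$$\int_Ae^\Lambda\,d\Pi\le e^{C(T^2+\beta(I)+L)}\,Z\int G\,d\Pi.\qquad∎$$

## 5. Proof of Theorem 2

We work with data in $\Omega$.

**Step 1: a local energy inequality.** By Lemma 7(a), $Z\ge e^{-Cn}$ and $\Pi(\cdot\mid Y)\le e^{Cn}\Pi(\cdot)$. The prior probability that $k>n$ or $\|\theta\|_\infty>n$ is at most $e^{-cnL}$. We may therefore discard that event.

Let $\Sigma_I$ be the sum of squares of the inner coefficients. Since $k$ is Poisson,
$$\int e^{\Sigma_I/(4\tau^2)}\,d\Pi\le\int2^{(k+q)/2}\,d\Pi\le C.$$
We claim that, outside posterior probability $C/n$,
$$\frac{\Sigma_I}{4\tau^2}-\Lambda_I(f)\le C_1\big(T_I^2+\beta(I)+L\big)\quad\text{for every clear }I.\tag{9}$$

Fix a grid interval $I$ and an integer $1\le T\le n$. Consider the event that $I$ is clear, $T-1\le T_I\le T$, and (9) fails for $I$. Lemma 8 applies with
$$G=\exp\big\{\Sigma_I/(4\tau^2)-C_1\big((T-1)^2+\beta(I)+L\big)\big\}.$$
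For large $C_1$ it bounds the posterior probability by $n^{-10}$. There are $O(n^9)$ pairs $(I,T)$, which proves the claim. From now on we assume (9).

**Step 2: the coefficients are $O(\sqrt L)$.** By (9), (5) and Lemma 7(a), there is $C_2\ge1$ such that
$$\Sigma_I\le C_2\big(T_I^2+n|I|+L\big)\quad\text{for every clear }I.\tag{10}$$
Suppose that $T:=\|\theta\|_\infty\ge C_3\sqrt L$, where $C_3$ is a sufficiently large constant. Call $B_j$ *short* if $n|S_j|<T\sqrt L$.

If $B_j$ is not short, its longest piece contains a clear interval $I$ with $|I|\ge|S_j|/(2q)$. In particular $n|I|\ge C_0L$. Combining (3), Lemma 7(c), (9) and (5) gives
$$|\theta_j|\le C\|f\|_I\le C\Big(1+\frac{T^2}{n|I|}\Big)\le\frac{CT}{\sqrt L}.$$
Hence, for large $n$, every $B_j$ with $\theta_j^2\ge T^2/(2C_2)$ is short.

Let $|\theta_{j_0}|=T$ and $r^*=\lceil4C_2^2\rceil+1$. Choose clear intervals $I_1\subset\dots\subset I_{r^*}$ such that

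* $I_1$ contains $S_{j_0}$;
* $I_{r+1}$ contains the $T\sqrt L/n$-neighbourhood of $I_r$ in $[0,1]$;
* $n|I_r|\le3rT\sqrt L$.

If $C_3$ is large, then $n|I_r|+L\le T^2/(2C_2)$ for all $r\le r^*$. So (10) gives
$$T^2\le\Sigma_{I_r}\le C_2T_{I_r}^2+T^2/2\le(C_2+\tfrac12)T^2.\tag{11}$$
It follows that some straddling coefficient of $I_r$ has square at least $T^2/(2C_2)$. Its B-spline is short, and is therefore inner for $I_{r+1}$. Thus $\Sigma_{I_{r+1}}\ge\Sigma_{I_r}+T^2/(2C_2)$.

This yields $\Sigma_{I_{r^*}}\ge(1+2C_2)T^2$, contradicting (11). We conclude that $\|\theta\|_\infty\le C_3\sqrt L$.

**Step 3: counting knots.** Let $I$ be clear, and write $m=m(I)$ and $\beta=\beta(I)$. By (9) and Step 2, $\Lambda_I(f)\ge-C(\beta+L)$. Sum Lemma 7(d) over the $m+1$ subintervals into which the knots divide $I$. With (5), this gives
$$\mathcal E_I(f-f_0)+\mathcal E_I(f-P_I)\le C\big(\beta+(m+1)L\big).\tag{12}$$

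Fix a grid interval $I$ and an integer $m\ge\max(2q,1+\beta/L)$. Let $A_{I,m}$ be the event that the preceding conclusions hold, $I$ is clear, and $I$ contains exactly $m$ knots $u_1<\dots<u_m$.

On this event Lemma 6(c) applies with $P=P_I$ and $\mathcal R=CmL$. For $1\le j\le d:=m-q$, it confines the coefficient of the B-spline supported on $[u_j,u_{j+q}]$ to a set $\Theta_j$. Let $E$ be the event that $m(I)=m$ and these $d$ constraints hold. It does not depend on the data, and
$$\Pi(E)\le\lambda^m\Big(\frac{CmL}n\Big)^{d/2}\int_{0<u_1<\dots<u_m<1}\ \prod_{j=1}^d(u_{j+1}-u_j)^{-1/2}\,du.$$
By Dirichlet's formula, the integral is at most $\pi^{d/2}/\Gamma(1+d/2)\le(C/d)^{d/2}$. Since $d\ge m/2$,
$$\Pi(E)\le\lambda^m(CL/n)^{m/4}\le n^{-m/5}.$$

On $I^\circ=[u_q,u_{m-q+1}]$, only inner B-splines contribute to $f$. The rest of $I$ consists of $2q$ intervals on which $f$ is a polynomial. By Lemma 7(d), they contribute at most $CL$ to $\Lambda_I(f)$. So Lemma 8 applies with $T=C_3\sqrt L$ and $G=n^Ce^{\Lambda_{I^\circ}(f)}1_E$. Because $E_0e^{\Lambda_{I^\circ}(f)}=1$ for each fixed spline,
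$$E_0\big[1_\Omega\Pi(A_{I,m}\mid Y)\big]\le e^{C(\beta+L)}n^{-m/5}.$$

Sum this over $m\ge C_4(1+\beta/L)$ and over the $O(n^8)$ grid intervals. For large $C_4$ the total is at most $C/n$. Outside these events, (12) gives (2) for every clear interval.

**Step 4: arbitrary intervals.** Enlarge $I$ by at most $n^{-2}$ at each end to a clear interval $I'$. This adds at most $CL$ design points. If $n|I|\ge C_0L$, then $P_I$ remains bounded on $I'$, so $\beta(I')\le\beta(I)+CL$. Otherwise $\beta(I')\le CL$. In both cases (2) for $I'$ implies (2) for $I$.

Finally, define $\mathcal G$ as the event that the two conclusions of the theorem hold. It does not involve the data. ∎

## 6. Proof of Theorem 1

### 6.1 The posterior prevents clusters

Fix $z\in[0,1]$ with $\rho:=\rho_n(z)\le1$. Put $h=h_n(z)$ and $W=W(z,h/2)$. Choose $P\in\mathcal P$ with $\|f_0-P\|_W\le\rho$. Since $nh=L/\rho^2\ge L$, (1) gives $\sum_{x_i\in W}(f_0-P)^2(x_i)\le CL$. Hence there is an integer constant $K$ such that, on $\mathcal G$,
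$$m(W)\le K,\qquad\mathcal E_W(f-P)\le KL.\tag{13}$$

**Proposition 9.** For every $\eta>0$ there are $\epsilon\in(0,1/2)$, $\delta_0>0$ and $C_\eta$ such that, whenever $\rho\le\delta_0$,
$$E_0\Big[1_\Omega\,\Pi\big(\mathcal G\cap\{S_j\subset W(z,\epsilon h)\text{ for some }j\}\mid Y\big)\Big]\le C_\eta n^\eta h\rho.$$

Lemma 8 loses an unspecified power of $n$, which is too much here. We use a gap in the knots around the cluster to make that power arbitrarily small.

*Proof.* Let $R\ge5$ be a constant, to be chosen at the end. In this proof $c$ and $C$ do not depend on $R$. Put $r_l=R^{-l}h/2$ and $\epsilon=R^{-K-3}/2$. Choose $\delta_0$ so small that $n\epsilon h=\epsilon L/\rho^2$ exceeds a sufficiently large multiple of $KL$.

**Isolating the cluster.** Consider the $K+3$ disjoint sets
$$\{x\in\mathbb R:r_l<|x-z|\le r_{l-1}\},\qquad1\le l\le K+3.$$
On $\mathcal G$, at least one of them contains no knot and contains neither $0$ nor $1$.

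Fix an $l$ whose set contains neither $0$ nor $1$. Put $r=r_l$, $U=W(z,r)$ and $V=W(z,Rr)\subset W$. Then $V\setminus U$ consists of one or two intervals of length $(R-1)r$, which we call the *flanks*. It suffices to treat the event
$$A=\mathcal G\cap\{\text{the flanks contain no knot, and }S_j\subset U\text{ for some }j\}.$$

Set $m_0=q$ if $U\subset(0,1)$, and $m_0=0$ if $U$ contains $0$ or $1$. It cannot contain both. If $U$ contains $m\ge m_0$ knots, then there are exactly $m-m_0$ inner B-splines, and no B-spline reaches both sides of $U$. On $A$ we have $m_0<m\le K$.

**Coordinates for the outside.** Fix a reference configuration $u^0$ of $m_0$ knots in the interior of $U$. If $m(U)\ge m_0$, there is a unique spline with knots $(t\setminus U)\cup u^0$ that agrees with $f$ outside $U$. Let $\alpha$ be its coefficient vector, and put $\omega=(t\setminus U,\alpha)$.

We use the coordinates $(\omega,u,\theta^{\rm in})$, where $u=t\cap U$. The restriction of $f$ to $U^c$ depends only on $\omega$, and $\theta^{\rm out}=\Phi_u\alpha$ for a linear map $\Phi_u$.

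When the flanks contain no knots, Lemma 5(b) applies in both directions at each end of $U$ that has a flank, with $\kappa=2/(R-1)$. Thus $c\le\det\Phi_u\le C$. The vectors $\alpha$ and $\Phi_u\alpha$ differ in at most $2q$ entries, and
$$\|\Phi_u\alpha-\alpha\|_\infty\le\frac CR\min\{\|\alpha\|_\infty,\|\Phi_u\alpha\|_\infty\}.\tag{14}$$

Let $\mathcal O$ be the set of $\omega$ for which the flanks contain no knots, $\|\alpha\|_\infty\le C\sqrt L$, and
$$|f-P|\le\gamma:=C\sqrt{L/(nRr)}\quad\text{on the flanks}.$$
With suitable constants, $A\subset\{\omega\in\mathcal O\}$. This follows from the coefficient bound on $\mathcal G$, together with (14), (13) and Lemma 6(a).

For $\omega\in\mathcal O$, (14) gives $|\log g(\Phi_u\alpha)-\log g(\alpha)|\le CL/R$. Therefore, on $\{\omega\in\mathcal O,\ m(U)\ge m_0\}$, the prior lies between $cn^{-C/R}$ and $Cn^{C/R}$ times the measure
$$\nu(d\omega)\,\Pi_U(du)\,g(\theta^{\rm in})\,d\theta^{\rm in}.\tag{15}$$
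Here $\Pi_U$ is the Poisson law on $U$, and $\nu$ combines the Poisson law outside $U$ with $g(\alpha)\,d\alpha$. Define
$$\mu(d\omega)=1_{\mathcal O}(\omega)\,e^{\Lambda_{U^c}(f)}\,\nu(d\omega).$$
This finite measure depends only on the observations outside $U$. We may assume that $\mu(\mathcal O)>0$, since otherwise $A$ is null.

**The denominator.** Let $\omega\in\mathcal O$, and let $u$ be any configuration of exactly $m_0$ knots. In the B-spline basis of $V$, every support then contains a flank. By (3), all coefficients of $(f-P)|_V$ are at most $C\gamma$ in absolute value. Since $\rho\le C\gamma$, we obtain $\|f-f_0\|_U\le C\gamma$.

As $nr\ge L$, we have $\gamma\le C/\sqrt R$ and $N(U)\gamma^2\le CL/R$. Apply Lemma 7(b) on each of the at most $q+1$ subintervals into which $u$ divides $U$. This gives $\Lambda_U(f)\ge-CL/\sqrt R$ on $\Omega$.

The Poisson probability of exactly $m_0$ knots in $U$ is at least $cr^{m_0}$. Hence (15) gives
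$$Z\ge c\,n^{-C/\sqrt R}\,r^{m_0}\mu(\mathcal O)\quad\text{on }\Omega.\tag{16}$$

**The numerator.** On $A$, let $\Delta$ be the gap between the first two knots in $U$ if $m_0=q$. If $m_0=0$, let it be the gap between the boundary point of $[0,1]$ in $U$ and the nearest knot. In either case this gap lies in the support of an inner B-spline.

By (13) and Lemma 6(c), the coefficient of that B-spline is confined to a set of prior probability at most $C\sqrt{L/(n\Delta)}$. Uniformly in $\omega$, it follows that
$$\iint1_A\,g(\theta^{\rm in})\,d\theta^{\rm in}\,\Pi_U(du)\le C\sqrt{\frac Ln}\sum_{m=m_0+1}^Kr^{m-1/2}\le Cr^{m_0}\sqrt{\frac{rL}n}.\tag{17}$$

**Comparison.** Insert (16) into Bayes' formula, and bound the prior in the numerator using (15). Then drop $1_\Omega$ and take the expectation over the observations inside $U$, holding the others fixed. Neither $\mu$ nor $A$ depends on those observations, and $e^{\Lambda_U(f)}$ has mean one. After applying (17), the factor $r^{m_0}\mu(\mathcal O)$ cancels. This leaves
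$$E_0\big[1_\Omega\Pi(A\mid Y)\big]\le Cn^{C/\sqrt R}\sqrt{rL/n}\le Cn^{C/\sqrt R}h\rho.$$
Choose $R$ with $C/\sqrt R\le\eta$, and sum over $l$. ∎

### 6.2 Uniformity and the pointwise bound

The function $h_n$ is positive and $1$-Lipschitz. Indeed, if $|x-y|<h<h_n(y)$, then $W(x,h-|x-y|)\subset W(y,h)$, so $h_n(x)\ge h-|x-y|$.

We may assume that $\delta\ge\sqrt{L/n}$, since otherwise no $x$ qualifies. Take $M\ge2/\delta_0$.

Set $z_0=0$ and $z_{i+1}=\min\{1,z_i+\epsilon h_n(z_i)/2\}$, stopping at $1$. On $[z_i,z_{i+1}]$, both $h_n$ and $\rho_n$ are within a factor of two of their values at $z_i$. Hence
$$\sum_{i:\,\rho_n(z_i)\le2\delta}h_n(z_i)\rho_n(z_i)\le\frac C\epsilon\int_0^1\min\{\rho_n,\delta\}.$$
For the last interval, which may be shorter, we used $h_n\rho_n\le\sqrt{L/n}\le\int\min\{\rho_n,\delta\}$.

Apply Proposition 9 at all these $z_i$, and add the $C/n$ coming from $\Omega^c$ and $\mathcal G^c$. Outside an event of the expected posterior probability stated in Theorem 1, $\mathcal G$ holds and none of the windows $W(z_i,\epsilon h_n(z_i))$ contains a B-spline support.

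Now let $\rho_n(x)\le\delta$ and $x\in[z_i,z_{i+1}]$. Use the notation of Section 6.1 with $z=z_i$. Every support $S_j$ containing $x$ leaves $W(z,\epsilon h)$, while $|x-z|\le\epsilon h/2$. So $|S_j\cap W|\ge\epsilon h/2$. This proves assertion 2.

Expand $(f-P)|_W$ in the B-spline basis of $W$. By (13) and Lemma 6(b), every coefficient that contributes at $x$ is at most $C\sqrt{L/(n\epsilon h)}$ in absolute value. The B-splines are nonnegative and sum to one, so
$$|f(x)-f_0(x)|\le C\epsilon^{-1/2}\rho_n(z)+\rho_n(z)\le M\rho_n(x).\qquad∎$$

## 7. Proof of Corollary 3

For (a), take $h=(L/n)^{1/(2s(x)+1)}$ in the formula for $\rho_n(x)$. Then apply Theorem 1 with $\delta=C(L/n)^{s_0/(2s_0+1)}$ and $\eta<s_0/(2s_0+1)$.

For (b), let $E_p(Q)$ be the error of best $L_p(Q)$ approximation of $f_0$ by $\mathcal P$. Whitney's theorem with the averaged modulus of smoothness [7, Ch. 6] gives
$$\sum_QE_p(Q)^p\le Ch^{sp}$$
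for any nonoverlapping intervals $Q$ with lengths in $[h,2h]$. Telescoping the best approximants along repeated bisections of $Q$ gives
$$E_\infty(Q)\le C\sum_{l\ge0}(2^{-l}h)^{-1/p}\max_{Q'}E_p(Q'),$$
where $Q'$ ranges over the $2^l$ equal parts of $Q$. Since $s>1/p$, Minkowski's inequality yields $\sum_QE_\infty(Q)^p\le Ch^{sp-1}$.

Apply this to a single window. Then apply it to windows with centres $2h$ apart, and integrate over their common shift. We obtain
$$\sup_xe(x,h)\le Ch^{s'},\qquad\int_0^1e(x,h)^p\,dx\le Ch^{sp}.$$

The first bound gives $\sup\rho_n\le\bar\rho:=C(L/n)^{s'/(2s'+1)}$. By Theorem 1 with $\delta=\bar\rho$ and small $\eta$, we have $|f-f_0|\le M\rho_n$ on all of $[0,1]$, with expected posterior probability tending to one.

For $y\ge\sqrt{L/n}$, the inequality $\rho_n(x)>y$ implies $e(x,L/(ny^2))>y$. So the second bound gives
$$|\{\rho_n>y\}|\le C(\varepsilon_n/y)^{r_0},\qquad\varepsilon_n=(L/n)^{s/(2s+1)}.$$
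For finite $r$ it follows that
$$\int_0^1\rho_n^r\le\varepsilon_n^r+C\varepsilon_n^{r_0}\int_{\varepsilon_n}^{\bar\rho}y^{r-r_0-1}\,dy.$$
Evaluating the integral gives the three stated rates. The case $r=\infty$ is the bound $\bar\rho$. ∎

## 8. Proof of Theorem 4

The numerical exponents are chosen for convenience. Let $\ell=\lceil n^{0.4}\rceil$. Let $f_0(x)=n^{-0.05}\sin(\pi nx/\ell)$ up to the last zero of this sine in $[0,1/2]$, and let $f_0=0$ afterwards. Put $Q(f)=\sum_i(f-f_0)^2(i/n)$.

**The posterior has many knots.** On each interval, project the noise onto the span of $f_0$ and $\mathcal P$. A chi-square bound and a union bound over intervals show that, with probability tending to one,
$$|\Lambda(f)+Q(f)/2|\le C(k+1)L+Q(f)/4\quad\text{for all splines }f.\tag{18}$$

Consider splines with $k=\lceil n^{0.7}\rceil$, with all pieces of length at most $2/k$, and with $|\theta_j-f_0(t_j)|\le1/n$ for all $j$. Each of the priors gives this set mass at least $\exp(-Cn^{0.7}L)$. Since $f_0$ is $\pi n^{0.55}$-Lipschitz, these splines have $Q(f)\le Cn^{0.7}$. Thus (18) gives $Z\ge\exp(-Cn^{0.7}L)$.

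By Fubini's theorem, $E_0\int_{k>n^{0.71}}e^\Lambda\,d\Pi\le\exp(-cn^{0.71})$. So the posterior concentrates on $k\le n^{0.71}$. By (18), it then concentrates on $Q(f)\le n^{0.72}$.

The $q$th difference with step $\ell/n$ annihilates $\mathcal P$ and multiplies the sine by $(-2)^q$. Hence every knot-free block of $(q+1)\ell$ consecutive design points in the oscillating region contributes at least $c\ell n^{-0.1}$ to $Q(f)$. That region contains at least $cn/\ell$ disjoint blocks. If half of them were knot-free, we would have $Q(f)\ge cn^{0.9}$. Therefore the posterior concentrates on $k\ge cn^{0.6}$.

**All pieces are short.** We claim that the posterior concentrates on splines whose pieces all have length at most $n^{-0.04}$. For equally spaced knots this is now immediate.

For uniform knots with geometric $k$, let $A$ be the event that $k\ge cn^{0.6}$, that $Q(f)\le n^{0.72}$, and that the longest piece $J=[t_r,t_{r+1}]$ has length greater than $n^{-0.04}$. On $A$, (4) gives $\|f\|_J\le C$. By (3), the coefficients $\theta_{r-q+1},\dots,\theta_r$ are bounded.

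Insert a knot $u$ in the middle third of $J$. By the knot insertion formula [4], the same spline has coefficients $\theta_j'=w_j\theta_j+(1-w_j)\theta_{j-1}$. Here $w_j=1$ for $j\le r-q+1$, $w_j=0$ for $j>r$, and otherwise
$$w_j=\frac{u-t_j}{t_{j+q-1}-t_j}\in\Big[\frac1{3q},1\Big].$$
Then add a number $\zeta\in[-n^{-1/2},n^{-1/2}]$ to $\theta'_{r+1}$. The resulting map $(t,\theta,u,\zeta)\mapsto(t',\theta')$ has four properties.

* Its Jacobian is at least $c$.
* It multiplies the prior density by at least $c(k+1)$. Indeed, the density of $k$ ordered knots is $k!\,\Pi(k)$, and $\Pi(k+1)/\Pi(k)$ is constant.
* It multiplies the likelihood by at least $e^{\zeta X-1/2}$, where $X$ does not depend on $\zeta$. The integral of this factor over $\zeta$ is at least $cn^{-1/2}$.
* It is at most $3n^{0.04}$-to-one, because the inserted knot is at distance at least $n^{-0.04}/3$ from its neighbours.

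Changing variables gives
$$c\,n^{0.6}\,n^{-0.04}\,n^{-1/2}\,\Pi(A\mid Y)\le3n^{0.04}.$$
So $\Pi(A\mid Y)\le Cn^{-0.02}$, which proves the claim.

**The posterior is too diffuse.** Fix knots whose pieces all have length at most $n^{-0.04}$. Choose $j$ with $B_j(3/4)\ge1/q$. Given the knots and the other coefficients, the posterior of $\theta_j$ is normal, with precision
$$\tau^{-2}+\sum_iB_j(i/n)^2\le Cn^{0.96}.$$
The conditional density of $f(3/4)$ is therefore at most $Cn^{0.48}$. The conditional probability that $|f(3/4)|\le n^{-0.49}$ is at most $Cn^{-0.01}$, which tends to zero. ∎
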